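# A finitely generated simple group acting minimally on its space of left orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an infinite simple left-orderable group with four generators in which the conjugates of every left order are dense in the space of all left orders. This answers Question 6 of Navas's 2018 ICM problem list.

## 1. Introduction

Identify a left order on a group $G$ with its positive cone $P$. The space $\mathrm{LO}(G)$ of left orders is compact, with basic open sets $\{P:S\subset P\}$ for finite $S\subset G$, and $G$ acts on it by conjugation. Navas [Na, Question 6] asked:

> Does there exist a finitely-generated, left-orderable group for which the conjugacy action on its space of left orders is minimal (that is, all the orbits are dense)?

The best previous results that we know of are the following.

* Clay [Cl] and Rivas [Ri] showed that nonabelian free groups have a dense orbit. These actions are not minimal, because bi-orders are fixed points.
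* Clay [Cl] found a minimal example that is not finitely generated. It is an increasing union of Tararin groups.
* Mann and Triestino [MT] showed that the action of $\langle a,b,c\mid a^2=b^3=c^7=abc\rangle$ has exactly two minimal components.
* Brum, Matte Bon, Rivas and Triestino [BMRT] constructed finitely generated groups acting minimally on their Deroin space, which is a quotient of $\mathrm{LO}(G)$. They point out that their groups do not act minimally on $\mathrm{LO}(G)$.

**Theorem.** *There is an infinite simple left-orderable group $G$, generated by four elements, whose conjugation action on $\mathrm{LO}(G)$ is minimal.*

The question is related to work of Calderoni and Clay [CC, §4.3 and §5]. They obtain closed invariant subsets of $\mathrm{LO}(G)$ from lexicographic constructions and from constraints satisfied by all conjugates of an order. For finite $S\subset G$, the set
$$\{P:\text{no conjugate of }P\text{ contains }S\}$$
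is of the latter kind. The action is minimal exactly when each of these sets is empty or is all of $\mathrm{LO}(G)$. We arrange this for one $S$ at a time, by adding relations while retaining an action on the line. Lexicographic orders coming from point stabilizers are handled by a lexicographic blow-up.

The main new tool is a class of presentations, satisfying a kind of small cancellation condition, that can always be solved in homeomorphisms of the line (§3).

We also borrow the following ideas. The ambient group in §2 is a continuous version of the groups in [HL, MBT, LM], and Lemma 2.1(b) is an analogue for it of the classification in [BMRT]. The use of sparse conjugates $a^{-n}ta^n$ in Lemma 4.1 goes back to [NN]; see also [LRM]. Lemma 3.2 adapts the amortized analysis of node splitting in B-trees. The proofs use only standard facts, namely the Schauder–Tychonoff theorem and the correspondence between left orders on countable groups and actions on the line [DNR].

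Words act from right to left and need not be reduced.

## 2. The ambient group

### A flow with a reversing symmetry

Define words by $w_0=\mathsf d$ and $w_{n+1}=w_n\mathsf c\,w_n^{-1}$. Let $X$ be the subshift of bi-infinite words whose finite subwords occur in some $w_n$, and let $\theta$ be the shift. For $m>n$, the word $w_m$ consists of copies of $w_{n+1}^{\pm1}$ separated by single letters, and each copy contains $w_n$. Hence $X$ is minimal.

The involution $(\iota x)_n=x_{-n}^{-1}$ preserves $X$. It preserves no $\theta$-orbit. Otherwise a subword of length one or two would equal its own inverse, whereas the letters $\mathsf c^{\pm1}$ and $\mathsf d^{\pm1}$ alternate. In particular, $X$ is not a periodic orbit.

Let $Y=(X\times\mathbb R)/((x,s+1)\sim(\theta x,s))$. The suspension flow $y\mapsto y+s$ is free and minimal. Its orbits, called *leaves*, carry the order and metric of $\mathbb R$. Intervals, lengths and inequalities always refer to leaves. The involution $\iota[x,s]=[\iota x,-s]$ reverses the flow and preserves no leaf.

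A *box* is a set $[X'\times I]$, with $X'$ clopen and $I$ a bounded open interval, such that $X'\times\bar I$ embeds in $Y$ disjointly from its $\iota$-image. Every compact interval in a leaf lies in boxes with $X'$ arbitrarily small.

A *section* is a nonempty $\iota$-invariant finite union of sets $[X'\times\{s\}]$, with $X'$ clopen. It cuts the leaves into bounded open intervals, its *arcs*. These have finitely many lengths, the largest of which is the *mesh*.

Data attached to the points or arcs of a section are *regular* if they are locally constant and compatible with $\iota$. The involution has a clopen fundamental domain on the space of points of a section, and also on the space of arcs. So any choice that can be made locally can be made regularly.

### Homeomorphisms

Let $\mathcal G$ be the group of homeomorphisms $g(y)=y+\tau_g(y)$ of $Y$ that have continuous displacement $\tau_g$, are increasing on leaves, and commute with $\iota$. It is a topological group for the metric $d(g,h)=\max|\tau_g-\tau_h|$. Put $\|g\|=d(g,1)$. The set of displacements of elements of $\mathcal G$ is convex.

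A *partial map* is a leafwise increasing bijection between two sections, with regular displacement. Its affine interpolation along leaves belongs to $\mathcal G$. These interpolations form a subgroup $\mathcal G_0$. It is dense, as one sees by approximating a displacement by a regular function on a fine section.

For a box $U$, let $\mathcal G_U$ be the subgroup of elements with compact support in $U\cup\iota U$. It is connected, by convexity. We need four elementary facts.

**(F1)** *Two points of a leaf can be mapped to one another by an element of $\mathcal G_0\cap\mathcal G_U$, for any box $U$ containing the interval between them.* Thus $\mathcal G_0$ acts minimally on $Y$, and the stabilizer in $\mathcal G$ of a point is transitive on each of the two adjacent half-leaves.

**(F2)** *For every $\delta>0$, the group $\mathcal G_0$ is generated by elements that fix pointwise a section of mesh less than $\delta$.*

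Take two disjoint sections $Z,Z'$ of mesh less than $\delta$. By convexity, it suffices to treat $g\in\mathcal G_0$ with $\|g\|$ very small. Interpolate the partial map equal to $g$ on $Z$ and to the identity on $Z'$. The result $g_1$ fixes $Z'$, and $g_1^{-1}g$ fixes $Z$.

**(F3)** *If a family of boxes $U$ covers the support of $g$, then $g$ lies in the group generated by the corresponding $\mathcal G_U$.*

Let $\chi\ge0$ be continuous, $\iota$-invariant, and $\frac12$-Lipschitz on leaves. Define the truncation $g_\chi\in\mathcal G$ to have displacement $\operatorname{median}(-\chi,\tau_g,\chi)$. Then $g_\chi^{-1}g$ has norm at most $2\|g\|$. It fixes the fixed points of $g$ and all points where $\chi\ge\|g\|$.

Choose such functions $\chi_1,\dots,\chi_n$, each compactly supported in some $U\cup\iota U$, with $\max_j\chi_j\ge c>0$ on the support of $g$. By convexity we may assume $\|g\|\le2^{-n}c$. Successive truncations then give the factorization.

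**(F4)** *Commutators are dense in $\mathcal G_U$.*

If $k\in\mathcal G_U$ squeezes the support of $g\in\mathcal G_U$ into very short intervals, then $gkg^{-1}k^{-1}$ is close to $g$.

**Lemma 2.1.**

(a) *Every nontrivial closed normal subgroup of $\mathcal G$ equals $\mathcal G$.*

(b) *Let $P\ne\mathcal G$ be a closed submonoid with $P\cup P^{-1}=\mathcal G$. Then there is $y\in Y$ with $gy\ge y$ for all $g\in P$.*

*Proof.* (a) Let $N$ be the subgroup. By (F1), every point is moved by some $g\in N$. The point therefore lies in a box $U$ such that $g$ moves $U\cup\iota U$ off itself. For $u,v\in\mathcal G_U$ we have $[u,v]=[[u,g],v]\in N$. Apply (F4) and (F3).

(b) The complement of the closed subgroup $K=P\cap P^{-1}$ is the disjoint union of the open sets $\mathcal G\setminus P$ and $\mathcal G\setminus P^{-1}$.

Suppose that $U\cup\iota U$ and $U'\cup\iota U'$ are disjoint and that $\mathcal G_{U'}\not\subset K$. We claim that $\mathcal G_U\subset K$. By approximation, choose $h\in(\mathcal G_0\cap\mathcal G_{U'})\setminus P$. It is described by finitely many compactly supported interval homeomorphisms. Each embeds in a flow with the same support, so $h$ lies on a one-parameter subgroup $(h^s)$ of $\mathcal G_{U'}$.

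For $g\in\mathcal G_U$ near $1$, we have $gh\notin P$ and $gh^{-1}\notin P^{-1}$. Hence $gh^s\in K$ for some $s$. The elements $g\in\mathcal G_U$ admitting such an $s$ form an open subgroup, which by connectedness is all of $\mathcal G_U$. Since the $h^s$ commute with one another and with $\mathcal G_U$, the group $K$ contains all commutators in $\mathcal G_U$. The claim follows from (F4).

Consequently, there is $y_0$ such that every point other than $y_0,\iota y_0$ lies in a box $U$ with $\mathcal G_U\subset K$. By (F3), $K$ contains every element whose support misses these two points. If $g$ fixes $y_0$, then $g_\chi^{-1}g$ is such an element for every constant $\chi>0$, and it tends to $g$ as $\chi\to0$. So $K$ contains the stabilizer of $y_0$.

By (F1), this stabilizer has just two other double cosets, $\{g:gy_0<y_0\}$ and $\{g:gy_0>y_0\}$. The proper submonoid $P$ must miss one of them. Take $y=y_0$ or $y=\iota y_0$ accordingly. ∎

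## 3. Schemes and their solutions

Let $A$ be a finite alphabet, with a partial map assigned to each letter. Write $\bar g\in\mathcal G_0$ for the interpolation of the partial map of $g\in A$.

A *completion on a leaf* extends the partial maps to increasing homeomorphisms of that leaf. A *global completion* $f:A\to\mathcal G$ extends them to elements of $\mathcal G$. A completion has an *edge* labelled $g$ from each point $y$ to $gy$. The edges already prescribed by the partial maps are called *marked*.

A word $r=x_n\cdots x_1$ and a point $y$ determine the *$r$-path* $y,x_1y,x_2x_1y,\dots$. Its edge at position $j$ is denoted $e_j(y)$. If $x_j$ is an inverse letter, that edge is traversed backwards. We locate an edge in $A\times Y$ by its label and its source.

**Definition.** A *scheme* $\Sigma$ consists of such partial maps and a finite set $R$ of words, called relators. Each $r\in R$ comes with the following data:

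* an integer $m_r\ge1$ and a real number $\omega_r>0$;
* a section $Z_r$ from whose points the $r$-paths are marked and closed; its arcs are called *$r$-bands*;
* a regular choice, for each $r$-band, of $40m_r$ positions in $r$, said to be *owned* by that band.

If $B=(z,z')$ owns position $j$, the open interval in $A\times Y$ between $e_j(z)$ and $e_j(z')$ is a *slot* of $B$. In every completion it equals $\{e_j(y):y\in B\}$. We require:

**(S1)** All slots are pairwise disjoint.

An edge in a slot of an $r$-band has *weight* $\omega_r$, and other edges have weight zero. The weight of a letter, or of its inverse, is the largest weight of an edge with that label. For each $r$-band $B$ we also require:

**(S2)** In every completion, and for every $y\in B$, the edges $e_j(y)$ at positions not owned by $B$ have total weight less than $m_r\omega_r$.

**(S3)** The letters at non-owned positions between the first and last owned positions have total weight less than $\omega_r/4$.

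The sums in (S2) and (S3) take finitely many values, so these inequalities hold with a uniform margin.

The *load* of a band is the number of marked edges in its slots. The scheme has *level at most $\lambda$* if each $r$-band has load at most $\lambda m_r$. A *solution* is a completion satisfying all relators. Put $H(\Sigma)=\langle A\mid R\rangle$.

A *refinement* keeps $A,R,m_r,\omega_r$, extends the partial maps, and enlarges the sections $Z_r$ by points whose $r$-paths are marked and closed. Each new band owns the same positions as the old band containing it. Slots only shrink, so (S1)–(S3) are inherited.

### Solving on one leaf

**Lemma 3.1.** *A scheme of level at most $16$ has a solution on every leaf, in which each letter $g$ without slots acts as $\bar g$.*

*Proof.* For an increasing bi-Lipschitz homeomorphism $\varphi$ of $[0,1]$, put $\mathcal L(\varphi)=\operatorname{ess\,sup}|\log\varphi'|$. This quantity is subadditive under composition and invariant under inversion. Its sublevel sets are convex and compact in the uniform topology.

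We first record a factorization. Fix $N>2$ and $\Lambda>0$. Every $D$ with $\mathcal L(D)\le\Lambda$ can be written, continuously in $D$, as
$$D=\xi_N\cdots\xi_1,\qquad \mathcal L(\xi_i)\le\max\Big(\log2,\frac{2\Lambda}{N-2}\Big).\tag{1}$$
To see this, put
$$u_j=e^{\Lambda(2j/(N-2)-1)},\qquad Q_j=\frac{\mathrm{id}+u_jD}{1+u_j}\qquad(0\le j\le N-2).$$
Consider the sequence $\mathrm{id},Q_0,\dots,Q_{N-2},D$. The ratio of consecutive derivatives lies in $[\frac12,2]$ at the first and last steps. At every other step its logarithm has absolute value at most $2\Lambda/(N-2)$. Take the $\xi_i$ to be the successive quotients.

For every $r$-band on the leaf, choose $N=20m_r$ of its slots that contain no marked edge. Call them *active*. Outside active slots, let each letter act by its interpolation. On an active slot of an $r$-band, allow any homeomorphism with the prescribed endpoint values whose affine normalization $\varphi:[0,1]\to[0,1]$ satisfies $\mathcal L(\varphi)\le\kappa\omega_r$. Here $\kappa$ is a large constant.

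These completions form a compact convex subset $\mathcal K$ of a countable product of copies of $C[0,1]$. We define a continuous self-map of $\mathcal K$.

Fix an element of $\mathcal K$ and an $r$-band $B$, and write $m=m_r$, $\omega=\omega_r$. Normalize affinely the intervals between the two boundary paths of $B$. Then $r$ acts on $B$ as
$$c_N\varphi_Nc_{N-1}\cdots c_1\varphi_1c_0,$$
where the $\varphi_i$ are the maps on the active slots of $B$, or their inverses. The maps $c_i$ depend continuously on finitely many coordinates of $\mathcal K$.

Below, $O(1)$ is independent of $\kappa$, of $B$, and of the element of $\mathcal K$. At inactive owned positions the letters act by their interpolations. So the chain rule, (S2) and (S3) give
$$\mathcal L(c_0),\ \mathcal L(c_N)\le\kappa m\omega+O(1),\qquad \sum_{0<i<N}\mathcal L(c_i)\le\kappa\omega/4+O(1).$$

Put $b_1=\mathrm{id}$, $b_i=c_{i-1}\cdots c_1$, and $D=(c_Nb_N)^{-1}c_0^{-1}$. For large $\kappa$ we have $\mathcal L(D)\le\Lambda:=3\kappa m\omega$. Factor $D$ by (1), and set $\psi_i=b_i\xi_ib_i^{-1}$. Then
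$$c_N\psi_Nc_{N-1}\cdots c_1\psi_1c_0=c_Nb_NDc_0=\mathrm{id}.\tag{2}$$
Since $N-2\ge18m$, for large $\kappa$ we also have
$$\mathcal L(\psi_i)\le\kappa\omega/3+\kappa\omega/2+O(1)\le\kappa\omega.$$

Replace $\varphi_i$ by $\psi_i$, simultaneously for all bands. By (S1), this defines a continuous map $\mathcal K\to\mathcal K$. It has a fixed point by the Schauder–Tychonoff theorem, and by (2) a fixed point is a solution. ∎

### Keeping loads bounded

Given a solution on a leaf, we can *split* an $r$-band at a point $y$ by adding $y$ to $Z_r$ and marking its $r$-path. For now this is an operation on that leaf only.

**Lemma 3.2.** *For each scheme $\Sigma_0$ there is a constant $C$ with the following property. Take a refinement of $\Sigma_0$ and a solution of it on a leaf, and mark finitely many further edges of that solution. Give each band $B$ on the leaf an integer quota $q(B)\ge1$, inherited under splitting. Define the excess of an $r$-band by*
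$$\operatorname{ex}(B)=\omega_r\max\big(0,\operatorname{load}(B)-q(B)m_r\big),$$
*and suppose that $E=\sum_B\operatorname{ex}(B)$ is finite.*

*Then at most $CE$ splittings suffice to make the load of every $r$-band $B$ at most $2q(B)m_r$. They take place within distance $C\log(2+E)$ of the bands that initially have positive excess.*

*Proof.* Suppose an $r$-band $B$ has load $n>2q(B)m_r$. Each marked edge in its slots is $e_j(y)$ for a unique owned position $j$ and a unique $y\in B$. Split at a median of these $n$ points, counted with multiplicity.

Before the newly marked edges are counted, each half has load at most $n/2$. The excess thus falls by at least $m_r\omega_r$. The new edges at owned positions lie in no slot after the split. By (S2), the other new edges increase the total excess by at most $(1-2c)m_r\omega_r$, where $c>0$ depends only on $\Sigma_0$.

Band lengths, and displacements of completions, are bounded in terms of $\Sigma_0$. So a splitting affects only bands within a bounded distance. Let $d_B$ be the distance from an initial band $B$ to the union of the bands with positive initial excess. Let its descendants inherit this number. Choose $\eta>0$, depending only on $\Sigma_0$, such that
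$$(1-2c)e^{\eta d_{B'}}\le(1-c)e^{\eta d_B}$$
whenever splitting $B$ can affect $B'$.

The nonnegative quantity $\sum_Be^{\eta d_B}\operatorname{ex}(B)$ starts at $E$. Splitting $B$ decreases it by at least $c\,m_r\omega_re^{\eta d_B}$. This proves that the process terminates, and gives both bounds. ∎

### Solving on all leaves

A finite modification on a leaf can be *transported*. A scheme is constant across a sufficiently thin box around any given compact interval. The same markings and splittings can therefore be made on each parallel interval of that box and, by reflection, on its $\iota$-image. Modifications sufficiently far apart along the leaves do not interact, because displacements and band lengths are bounded. This remains true when they come from different solutions.

**Proposition 3.3.** *Let $\Sigma$ have level at most $8$, and let $W$ be a section. There is a refinement of level at most $4$ in which every letter and its inverse are defined on $W$. Letters without slots keep their interpolations.*

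*Proof.* Let $L$ be a large integer. All implied constants below are independent of $L$.

There is a section $Z$ whose arcs have lengths in $[L,2L]$. Indeed, cover $[X\times\{0\}]$ by finitely many subsections that are $L$-separated on leaves. Go through them in order, keeping the points at distance at least $L$ from all points already kept.

*First round.* For $z\in Z$, put $I_z=[z-L/4,z+L/4]$ and take a solution on its leaf from Lemma 3.1. Mark the edges of this solution with an endpoint in $W\cap I_z$. Give quota $1$ to the bands meeting $I_z$, and quota $8$ to all others.

The total excess is $O(L)$, and it is located within $O(1)$ of $I_z$. Lemma 3.2 gives a modification with $O(L)$ new edges, located within $O(\log L)$ of $I_z$. For large $L$ it lies in $[z-L/3,z+L/3]$.

By transport and compactness, we can choose these modifications regularly in $z$. They do not interact. Together they give a refinement of level at most $16$, in which every $r$-band meeting some $I_z$ has load at most $2m_r$. An interval of length $2L$ still contains only $O(L)$ marked edges.

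*Second round.* For an arc $(z,z')$ of $Z$, put $I=[z+L/4,z'-L/4]$. Take a solution of the new scheme on its leaf from Lemma 3.1, and mark the edges with an endpoint in $W\cap I$. Give quota $2$ to the bands meeting $[z,z']$, and quota $16$ to all others.

Again the excess is $O(L)$ and is located within $O(1)$ of $I$. For large $L$, Lemma 3.2 gives a modification inside $[z+L/8,z'-L/8]$, after which all $r$-bands meeting $[z,z']$ have load at most $4m_r$. Choose these modifications regularly and perform them simultaneously. The result has level at most $4$.

For a letter without slots, every new edge lies on the graph of its interpolation, so that interpolation is unchanged. ∎

Apply the proposition repeatedly, with sections of mesh tending to zero. The interpolations and their inverses are uniformly Cauchy. They converge to a global completion $f$, which we call a *limit* of $\Sigma$. It has two properties.

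* **All global completions of a sufficiently late refinement in the sequence are as close to $f$ as we wish.** This follows from monotonicity.
* **The limit is a solution.** Suppose an open interval $I$ avoided all the sections $Z_r$ in the sequence. It would lie in nested bands owning a common position $j$. The fixed interval $e_j(I)$, computed using $f$, would then contain at most $4m_r$ marked edges at every stage. This is impossible because the meshes tend to zero. Thus $f(r)$ fixes a dense set and is the identity.

## 4. Adding relations

An *extension* of a scheme is a scheme that contains its letters and relators and extends its partial maps. A scheme *forces* a property if all its global completions have that property. Forced properties persist in extensions.

Call a scheme *anchored* if it has level at most $8$, has four *base letters* $a_1,t_1,a_2,t_2$, and comes with a cover $Y=V_1\cup V_2$ such that, for $i=1,2$:

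* $V_i$ is the union of a regular family of arcs of a section;
* $a_i$ and $t_i$ are marked as fixing the endpoints of these arcs;
* $\bar a_i$ has no fixed point in $V_i$, and $a_i$ has no slots;
* each slot of $t_i$ has its closure inside an arc of $V_i$.

Call it *good* if, in addition, the base letters generate $H(\Sigma)$. Proposition 3.3 preserves both properties.

Throughout this section the cover stays fixed. Choose $\delta>0$ such that every interval of length at most $\delta$ lies in $V_1$ or in $V_2$.

**Lemma 4.1 (eliminating a generator).** *In an anchored scheme, let $h$ be a non-base letter marked as fixing a section of mesh less than $\delta$. There is an anchored extension with the same letters in which a relator expresses $h$ in terms of the base letters.*

*Proof.* Regularly assign to each arc of the given section a type $i$ such that its closure lies in $V_i$. Merge adjacent arcs of equal type. This gives a section $Z\subset V_1\cap V_2$, fixed by $h$, whose arcs of type $i$ have closure in $V_i$.

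Form a closed set $W_i$ by removing end pieces of a fixed small length from every arc of $V_i$. Take this length so small that the interior of $W_i$ contains $Z$, the arcs of type $i$, the closures of the slots of $t_i$, and all endpoints in $V_i$ of marked $t_i$-edges. Let $\partial W_i$ be the section of endpoints of the intervals of $W_i$.

Choose $N$ such that, with $\alpha_i=\bar a_i^{\,N}$, the sets $\alpha_i^nW_i$ for $n\in\mathbb Z$ are pairwise disjoint. Put $M=40m_r$, where $m_r$ will be chosen below, and put $n_k=2^k-1$. Add the relator
$$r=h^{-1}w_2w_1,\qquad w_i=\prod_{k=1}^M a_i^{-Nn_k}t_i\,a_i^{Nn_k}.$$

Mark $t_i$ as fixing $\alpha_i^n\partial W_i$ for $|n|\le2^{M+1}$, and as fixing $\alpha_i^{n_k}Z$ for $1\le k\le M$. Mark the edges of $\bar a_i$ at $\bar a_i^{\,j}(Z\cup\partial W_i)$ for $|j|\le N2^{M+1}$. These markings are compatible with the old ones, lie in no old slot, and leave $\bar a_i$ unchanged.

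Set $Z_r=Z$. A band $B$ of type $i$ owns the $M$ occurrences of $t_i$. Its slots are the intervals $\alpha_i^{n_k}B$ with label $t_i$. The new slots are disjoint from one another and from the old slots, and contain no marked edges. Condition (S3) holds for $r$ because $a_i$ has weight zero.

To check (S2), consider a band $B$ of type $3-i$ and a path from a point of $B$ in any completion. Let $y_k$ be the point to which the factor of $w_i$ with index $k$ is applied. Every factor of $w_i$ fixes $Z$ and all $\alpha_i^n\partial W_i$ with $|n|\le2^M$. Thus all the $y_k$ lie in $B$, and if one lies in such a set $\alpha_i^nW_i$, then all do.

Suppose the $t_i$-edge of factor $k$ lies in a slot. That slot lies in $\alpha_i^{n_l}W_i$ for some $0\le l\le M$. We have $l\ne k$, since $B$ does not have type $i$. Hence $y_k\in\alpha_i^{n_l-n_k}W_i$. A nonzero difference $2^l-2^k$ determines $k$. So at most one non-owned $t_i$-edge has positive weight. The only other non-owned edge that can have positive weight is the $h$-edge.

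First choose $\omega_r$ so small that (S2) and (S3) persist for the old relators. This choice is independent of $M$, because each old sum grows by at most $\omega_r$ times the length of its relator. Then choose $m_r$ so that $m_r\omega_r$ exceeds twice the largest weight. This gives (S2) for $r$, and the scheme is still anchored. ∎

**Lemma 4.2 (adding parameters).** *Let $f$ be a limit of a good scheme, let $g_1,\dots,g_n\in\mathcal G_0$, and let $\eta>0$. There are a good extension and words $v_1,\dots,v_n$ such that the extension forces each old letter $x$ to be $\eta$-close to $f(x)$, and each $v_j$ to be $\eta$-close to $g_j$.*

*Proof.* Pass to a late refinement in the sequence defining $f$. Factor each $g_j$ as in (F2). For each factor add a new letter without slots. Its partial map is the restriction of that factor to a very fine section containing the section it fixes. Apply Lemma 4.1 to each new letter. ∎

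**Lemma 4.3 (two relations).** *There are nonempty open sets $O_k,O_k'\subset\mathcal G$, for $1\le k\le320$, depending only on $\delta$, with the following property. If a good scheme forces words $\mu_k,\nu_k$ to lie in $O_k,O_k'$ respectively, then it has a good extension with a new letter $h$ and the relators*
$$r_+=\prod_{k=1}^{160}\nu_kh\mu_k,\qquad r_-=\prod_{k=161}^{320}\nu_kh^{-1}\mu_k.$$

*Proof.* Divide the indices into four consecutive sets $I_1^+,I_2^+,I_1^-,I_2^-$ of size $80$, and put $I_i=I_i^+\cup I_i^-$.

For large $n$, the section $Z=[X\times(\frac1{4n}+\frac1{2n}\mathbb Z)]$ has mesh less than $\delta$. Give an arc type $1$ if its midpoint has coordinate in $\frac1n\mathbb Z$, and type $2$ otherwise. The types are regular and alternate.

For each $k\in I_i$, regularly choose:

* in every arc of type $i$, closed intervals $J_k\subset\operatorname{int}\widehat J_k$;
* in every arc of type $3-i$, a closed interval $T_k$.

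Make all the intervals $\widehat J_k$ and $T_k$ pairwise disjoint. We use the same symbols for their unions over the arcs.

Choose $\alpha_k\in\mathcal G_0$ mapping each closed arc of type $i$ onto its interval $J_k$, and mapping the interval between the two neighbouring components of $T_k$ onto the corresponding $\widehat J_k$. Put
$$D_i=Z\cup\bigcup_{l\in I_i}\partial T_l.$$
For $k\in I_i$ we have $\alpha_kD_i\subset\widehat J_k\setminus\operatorname{int}J_k$. Therefore these $320$ sections and $Z$ are pairwise disjoint. Let $3\eta$ be the smallest gap in their union, and define
$$O_k=\{\mu:d(\mu,\alpha_k)<\eta\},\qquad O_k'=O_k^{-1}.$$

Now let the scheme and words be given. By repeated use of Proposition 3.3, assume that the $\mu_k$-paths and $\nu_k^{-1}$-paths from $D_i$ are marked for all $k\in I_i$. Define the partial map of $h$ to fix $Z$ and to satisfy
$$h^{\pm1}(\mu_kp)=\nu_k^{-1}p\qquad(k\in I_i^\pm,\ p\in D_i).$$
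Call this edge $e(k,p)$. Both its ends are within $\eta$ of $\alpha_kp$. So $h$ is increasing, and its edges are ordered like the corresponding points of $Z\cup\bigcup\alpha_kD_i$. Each factor $\nu_kh^{\pm1}\mu_k$ with $k\in I_i^\pm$ fixes $D_i$ along marked paths.

Set $Z_{r_\pm}=Z$ and $m_{r_\pm}=2$. An $r_\pm$-band $(z,z')$ of type $i$ owns the occurrences of $h^{\pm1}$ indexed by $I_i^\pm$. Its slots lie between the consecutive marked edges $e(k,z)$ and $e(k,z')$, and correspond to components of the $J_k$. Hence the new slots are disjoint and contain no marked edges.

Consider a path from a band of type $3-i$. Suppose that a factor with index $k\in I_i^\pm$ is applied to a point outside $T_k$. Then its $h$-edge lies in the interval corresponding to a component of $\widehat J_k\setminus J_k$, and so has weight zero. All factors indexed by $I_i^\pm$ fix $D_i$, and hence preserve each $T_l$ with $l\in I_i$. It follows that at most one non-owned $h$-edge has positive weight.

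Choose $\omega_{r_+}=\omega_{r_-}=\omega$ so large that, in either relator, the letters other than $h^{\pm1}$ have total weight less than $\omega/4$. Then (S2) and (S3) hold. The old relators do not involve $h$ and are unaffected. Finally, apply Lemma 4.1 to $h$. ∎

Call a finite set $F$ of words *inconsistent* in $\Sigma$ if no homomorphism from $H(\Sigma)$ to a left-ordered group sends all of $F$ to strictly positive elements. Inconsistency persists in extensions.

**Proposition 4.4.** *Suppose a good scheme forces that every point of $Y$ is moved strictly to the left by some element of the finite set $F$. Then $F$ is inconsistent in some good extension.*

*Proof.* Let $f$ be a limit and fix $s_0\in F$. For $\varepsilon:\mathcal G_0\to\{\pm1\}$, let $P_\varepsilon$ be the monoid generated by $f(F)$ and all $g^{\varepsilon(g)}$. Its closure $P$ satisfies $P\cup P^{-1}=\mathcal G$, because $\mathcal G_0$ is dense. By Lemma 2.1(b) and the hypothesis, $P=\mathcal G$.

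Thus $f(s_0)P_\varepsilon$ meets each of the open sets in Lemma 4.3. This is witnessed by finitely many values of $\varepsilon$. By compactness of $\{\pm1\}^{\mathcal G_0}$, there is a single finite set $\Gamma\subset\mathcal G_0$ such that, for every $\varepsilon\in\{\pm1\}^\Gamma$, the witnesses can be formed from $f(F)$ and the $g^{\varepsilon(g)}$ with $g\in\Gamma$.

Apply Lemma 4.2 with sufficiently small $\eta$, obtaining words $v_g$ for $g\in\Gamma$. For every $\varepsilon\in\{\pm1\}^\Gamma$ we now have words $\mu_k,\nu_k$ satisfying the hypothesis of Lemma 4.3. Each is a product of elements of $F\cup\{v_g^{\varepsilon(g)}:g\in\Gamma\}$ that includes the factor $s_0$. Apply Lemma 4.3 once for each $\varepsilon$, with a new letter $h_\varepsilon$.

Suppose a homomorphism to a left-ordered group made all of $F$ positive. Choose $\varepsilon$ with $v_g^{\varepsilon(g)}\ge1$ for every $g\in\Gamma$. Either $h_\varepsilon\ge1$ or $h_\varepsilon^{-1}\ge1$. One of the two relators associated with $\varepsilon$ is then a product of elements $\ge1$, at least one of which is $>1$. This is a contradiction. ∎

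**Proposition 4.5.** *Let $u,v$ be words, and suppose a good scheme forces $u\ne1$. There is a good extension $\Sigma'$ such that $v$ lies in the normal closure of $u$ in $H(\Sigma')$.*

*Proof.* Let $f$ be a limit. The $\mathcal G_0$-conjugates of $f(u)$ generate a subgroup whose closure is normal in $\mathcal G$. This subgroup is dense by Lemma 2.1(a).

Using Lemma 4.2, we can therefore apply Lemma 4.3 with all $\mu_k,\nu_k$ equal to products of conjugates of $u^{\pm1}$, except that $\mu_1$ is $v$ times such a product. Modulo $u$, the two relators give $vh^{160}=1$ and $h^{-160}=1$. Hence $v=1$ modulo $u$. ∎

## 5. Deciding one basic open set

An element that fixes a point may still be positive in a lexicographic order based at that point. The next lemma makes such positivity visible on $Y$. It is the only step that changes the cover $V_1,V_2$.

**Lemma 5.1.** *Let $\Sigma$ be a good scheme of level at most $4$, with limit $f$. Let $S$ be a finite set of words that is not inconsistent in $\Sigma$. Suppose there is $y\in Y$ with $f(s)y\ge y$ for all $s\in S$. Then some good refinement forces that there is a point moved strictly to the right by all of $S$.*

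*Proof.* By dynamical realization, $H(\Sigma)$ has an action $\rho$ on $[0,1]$ by increasing homeomorphisms with $\rho(s)(\frac12)>\frac12$ for all $s\in S$.

Let $\ell$ be the leaf of $y$, and let $Q$ be the countable orbit of $y$ under $f$. Order the set
$$\Omega=(\ell\times\{0\})\cup(Q\times[0,1])$$
lexicographically. This is the usual Denjoy blow-up, and it is order-isomorphic to $\mathbb R$. The group $H(\Sigma)$ acts on it by
$$g(x,u)=(f(g)x,\rho(g)u).$$
Every element of $S$ moves $y'=(y,\frac12)$ strictly to the right.

The endpoints of marked edges form a closed discrete subset of $\ell$. We can therefore identify $\Omega$ with $\ell$ by an order isomorphism taking $(z,0)$ to $z$ for every such endpoint $z$. The blown-up action becomes a solution $f'$ of $\Sigma$ on $\ell$.

Mark the paths of the words of $S$ from $y'$. Apply Lemma 3.2 with every quota equal to $4$. This gives a finite modification on $\ell$ after which every $r$-band has load at most $8m_r$.

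It remains to restore the anchoring. For an arc $(p,q)$ of $V_i$ on $\ell$, let $p'$ be the largest point of $\Omega$ lying over $p$. Both $f'(a_i)$ and $f'(t_i)$ fix $p'$. Since $f(a_i)=\bar a_i$, the map $f'(a_i)$ moves all points of $(p',q)$ in the same direction.

For each of the finitely many arcs $(p,q)$ of $V_i$ containing a new marked $a_i$-edge, replace the arc by $(p',q)$, and mark $a_i$ and $t_i$ as fixing $p'$. Every old marked point of $(p,q)$ lies in $(p',q)$. So $(p',q)$ still contains the closures of the relevant $t_i$-slots, and these last markings change no load.

The arc $(p',q)$ contains at least one marked $a_i$-edge, and all its marked $a_i$-edges move in the same direction. Thus the new interpolation of $a_i$ has no fixed point there. The new arcs still cover the leaf, because every point of $\Omega$ lying over $(p,q)$ belongs to $(p',q)$.

Transport this finite modification, including the change of arcs, across a long thin box and its $\iota$-image. The result is the required good refinement. ∎

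**Proposition 5.2.** *Given a good scheme and a finite nonempty set $S$ of words, there is a good extension in which one of the following holds.*

1. *The set $S$ is inconsistent.*
2. *There are words $v_1,\dots,v_n$ such that, for every $(s_1,\dots,s_n)\in S^n$, the set $\{v_j^{-1}s_j^{-1}v_j:1\le j\le n\}$ is inconsistent.*

*Proof.* Assume that $S$ is not already inconsistent. Refine to level at most $4$ and take a limit $f$.

Suppose first that every point of $Y$ is moved strictly to the left by some element of $f(S)$. By compactness of $Y$, this is an open condition on $f$. It is therefore forced by a good refinement, and Proposition 4.4 gives (1).

Otherwise Lemma 5.1 applies. For a limit $f_1$ of the resulting scheme, the open set
$$O=\{y:f_1(s)y>y\text{ for all }s\in S\}$$
is nonempty. By (F1) and compactness, there are $g_1,\dots,g_n\in\mathcal G_0$ with $Y=\bigcup_jg_j^{-1}O$. This condition is stable under small perturbations of $f_1$ and of the $g_j$. So Lemma 4.2 gives words $v_j$ and a good extension forcing that
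$$\text{for every }y\in Y\text{ there is }j\text{ with }sv_jy>v_jy\text{ for all }s\in S.$$
For any $(s_1,\dots,s_n)\in S^n$, every point is then moved strictly to the left by some $v_j^{-1}s_j^{-1}v_j$. Apply Proposition 4.4 to each of these finitely many sets to obtain (2). ∎

## 6. Proof of the theorem

Start with the four base letters and no relators. Let $V_1$ and $V_2$ be the complements of $[X\times\{0\}]$ and $[X\times\{\frac12\}]$, respectively. Mark $a_i$ and $t_i$ as fixing the endpoints of the arcs of $V_i$. Mark $a_i$ as moving the midpoint of each of these arcs by $\frac14$, in a regularly chosen direction. This is a good scheme $\Sigma_0$.

Construct successive good extensions $\Sigma_0,\Sigma_1,\dots$ by interleaving the following tasks.

* For each finite nonempty set $S$ of words in the base letters, apply Proposition 5.2.
* Consider each pair $(u,v)$ of words in the base letters infinitely often. Whenever the pair is considered and the current scheme forces $u\ne1$, apply Proposition 4.5.
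* Use Proposition 3.3 to make the meshes of the domains and ranges of all partial maps tend to zero.

Let $f_n$ be a limit of $\Sigma_n$. For every letter $x$, the maps $f_n(x)$ and their inverses converge uniformly. Write $f(x)\in\mathcal G$ for the limit. Since each $f_n$ is a solution, $f$ satisfies every relator. Put
$$G=\langle f(a_1),f(t_1),f(a_2),f(t_2)\rangle.$$
Because all the schemes are good, $f$ defines a surjection $H(\Sigma_n)\to G$ for each $n$. From now on we identify words with their images in $G$.

**Left-orderability.** Every leaf is dense, so $G$ acts faithfully on a leaf by increasing homeomorphisms. Hence $G$ is left-orderable. It is nontrivial because $a_1$ moves a marked point, and it is therefore infinite.

**Simplicity.** If $u\ne1$ in $G$, then every sufficiently late scheme forces $u\ne1$. The second task then puts every $v\in G$ in the normal closure of $u$.

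**Minimality.** Let $P\in\mathrm{LO}(G)$, and let $S$ be a finite nonempty subset of some positive cone of $G$. Represent its elements by words in the base letters. This set of words is never inconsistent, so alternative (2) of Proposition 5.2 held when it was treated. Let $v_1,\dots,v_n$ be the words obtained there.

Suppose that for every $j$ there were $s_j\in S$ with $v_j^{-1}s_jv_j\notin P$. Since $s_j\ne1$, all the elements $v_j^{-1}s_j^{-1}v_j$ would belong to $P$. This contradicts their inconsistency. Thus
$$S\subset v_jPv_j^{-1}\quad\text{for some }j.$$
The orbit of $P$ therefore meets every nonempty basic open set of $\mathrm{LO}(G)$, and the action is minimal. ∎
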